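\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{theorem}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
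\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\ol}{\overline}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Crystalline companions from trace functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an algebraic lisse Weil sheaf on a smooth scheme over a finite field.
A theorem of Kedlaya, completing a conjecture of Deligne, provides an overconvergent $F$-isocrystal with the same characteristic polynomials of Frobenius.
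We give a short proof, with no moduli stacks, no induction on dimension, and no case distinction on Newton polygons.
We first show that modulo any power of $p$, the Mellin transform of the trace function is computed by a finite automaton; this yields the unit-root representation of the companion.
We then obtain the companion from the coefficients of the overconvergent periods of this representation, by interpolating along one generic curve.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Overview}
Fix a finite field $k$ of characteristic $p$ and a smooth separated $k$-scheme $X$ of finite type.
For a prime $\ell$, an \emph{$\ell$-adic coefficient} on $X$ is a lisse Weil $\Qbar_\ell$-sheaf if $\ell \neq p$, and an overconvergent $F$-isocrystal with coefficients in $\Qbar_p$ if $\ell = p$.
It is \emph{algebraic} if at every closed point $x$, the characteristic polynomial of the geometric Frobenius $F_x$ has algebraic coefficients.
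Having identified the algebraic closures of $\QQ$ in $\Qbar_\ell$ and $\Qbar_{\ell'}$, we call an $\ell$-adic and an $\ell'$-adic coefficient \emph{companions} if they are algebraic and have the same polynomials.
A $p$-adic companion is said to be \emph{crystalline}.

This paper gives a new proof of the following two statements, the main results of Kedlaya's paper \cite{K2}.
The first is Deligne's conjecture \cite[1.2.10]{weil2} for smooth schemes.

\begin{theorem} \label{T:deligne}
Let $\ell$ be any prime, and let $\calE$ be an irreducible $\ell$-adic coefficient on $X$ whose determinant has finite order.
Let $\alpha$ run over the eigenvalues of the $F_x$.
\begin{enumerate}
\item[(i)] Every complex absolute value of $\alpha$ is $1$.
\item[(ii)] The characteristic polynomials of the $F_x$ are defined over one number field.
\item[(iii)] Each $\alpha$ is a unit at the finite places prime to $p$.
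\item[(iv)] For $v$ a valuation above $p$, we have $v(\alpha) \leq \frac12 \rank(\calE)\, v(\#\kappa(x))$.
\item[(v)] For each prime $\ell' \neq p$ and each identification as above, $\calE$ has an irreducible $\ell'$-adic companion whose determinant has finite order.
\item[(vi)] The same holds for $\ell' = p$.
\end{enumerate}
\end{theorem}

\begin{theorem} \label{T:companion}
For all primes $\ell, \ell'$ and each identification as above, every algebraic $\ell$-adic coefficient on $X$ has an $\ell'$-adic companion.
\end{theorem}

Both are proved in \S\ref{sec:final}. As in \cite{K2}, what has to be supplied is (vi) for $\dim X > 1$.

\subsection{Prior results}
On curves, both theorems come from the Langlands correspondence of L.~Lafforgue \cite{lafforgue} and Abe \cite{abe}, with the bound in (iv) due to V.~Lafforgue \cite{vlafforgue}.
In higher dimension and for $\ell \neq p$, parts (i), (iii), (iv) follow by restriction to curves; part (ii) is due to Deligne \cite{deligne-finite}, and part (v) to Drinfeld \cite{drinfeld}, who used a method of Wiesend.
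Abe--Esnault \cite{abe-esnault} and Kedlaya \cite{K1} extended (i)--(v) to $\ell = p$. We take all of this as known.

The only earlier proof of (vi) known to us is that of \cite{K2}.
It fibers $X$ in curves and argues by induction on the dimension.
The companions on the fibers give points on moduli stacks of truncated $F$-crystals, which are controlled by an integral form of cohomological rigidity.
When the least generic slope has multiplicity one, a variant of Wiesend's method gives the unit-root character; the minimal slope theorem of Tsuzuki and D'Addezio then singles out a generic fiber, which is spread out using companions on divisors.
Two further arguments handle the other multiplicities, one with Azumaya algebras and independence of $\ell$ of monodromy groups, the other with pro-$p$ fundamental groups.

We keep two ideas from \cite{K2}. One is a bound on lattices in isocrystals on curves, which we reprove in the form we need (Lemma~\ref{L:lattice}).
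The other is to construct the unit-root representation first, and to recognize the companion by the minimal slope theorem.
No result of \cite{K2} is assumed. The remaining constructions of that paper are replaced by the two steps below, which apply in all dimensions and for all multiplicities.

\subsection{Trace functions and automata}
We may assume that $X$ is open in $\GG_m^n$ and that the least slope of $\calE$ is $0$.
Let $f$ be the trace function of $\calE$ on $\FF_{p^d}$-points, reduced modulo $p^N$.
Its Mellin transform is a function of $n$ integers, each having $d$ digits in base $p$.
Separating the low digits from the high digits arranges its values in a matrix.
We prove that the rank of this matrix is bounded independently of $d$ (Proposition~\ref{P:width}).

For $n=1$, this holds because $f$ is the trace of a product of $d$ Frobenius matrices.
For $n>1$, we combine the low digits of one variable with the high digits of another by means of an explicit kernel.
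The result is a function of one variable, which is controlled by $\ell$-adic direct images of $\calE$, and hence by the case of curves.
The bound on ranks produces a finite automaton, and the automaton produces a finite cover of a dense open subset of $X$, much as in Christol's theorem \cite{christol}.
These covers assemble into the unit-root representation $\rho$.

\subsection{Periods and the generic curve}
Over the perfection, every $p$-adic representation has overconvergent periods (compare \cite{kedlaya-liu}).
We expand the periods of $\rho$ in fractional powers of the coordinates, and let $M$ be the span of the coefficients and their derivatives over the field of overconvergent functions.
This is close in spirit to the $\dagger$-hull of \cite{daddezio} and to Colmez's $D^\natural$ \cite{colmez}.
If $M$ has finite dimension, then it is an overconvergent $F$-isocrystal, and the companion is a constituent of its dual.

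Along a generic curve, an ultraproduct of companions on curves supplies a linear relation among the values of a period at $r+1$ nearby points.
If the curve has degree $r$, we can move one of these points in any direction while fixing the others.
This bounds the dimension of $M$ (\S\ref{subsec:finite}).

\section{Coefficient objects}

We collect here the results that we use without proof, and one piece of semilinear algebra.

\subsection{Known results on companions}

\begin{notation}
Coefficient objects do not depend on the base field, so we regard all schemes as schemes over $\FF_p$.
A \emph{curve} is smooth, connected and of dimension $1$.
Until Corollary~\ref{C:main} we assume $\ell \neq p$, and we fix embeddings of $\Qbar$ into $\Qbar_\ell$ and $\Qbar_p$.
We always write $Q = p^d$; for an $\FF_Q$-point $x$, $F_x$ is the geometric Frobenius over $\FF_Q$.
We write $\sigma$ for the Witt vector Frobenius, $[\,\cdot\,]$ for the Teichm\"uller map, and $G_\kappa$ for the absolute Galois group of a field $\kappa$.
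The \emph{digits} of $\sum p^i[y_i]$ are the $y_i$.
On rings of functions in given coordinates, $\sigma$ raises the coordinates to the $p$-th power, and $\dagger$ denotes weak completion.
When no coefficient field is named, $F$-isocrystals are $\QQ_p$-linear with a $p$-power Frobenius $\varphi$, and $F_x$ acts as $\varphi^d$.
A coefficient object on a curve is \emph{docile} if its local monodromy is unipotent.
\end{notation}

\begin{theorem} \label{T:known}
Parts \emph{(i)--(v)} of Theorem~\ref{T:deligne} hold, as do the following statements.
\begin{enumerate}
\item[(a)] On a connected scheme, every coefficient object has a constant twist whose determinant has finite order.
\item[(b)] An algebraic coefficient object has its characteristic polynomials over one number field. It has \'etale companions, and on a curve it has crystalline companions.
\item[(c)] Companions are unique up to semisimplification. They preserve irreducibility, finiteness of the order of the determinant, and (on curves) docility.
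\item[(d)] A coefficient object has a crystalline companion if its restriction to a dense open subscheme does.
\item[(e)] Given a number field $E \subset \Qbar_p$ and a bound on the rank, there is a finite extension $L$ of $\QQ_p$ over which all semisimple $p$-adic coefficients with characteristic polynomials over $E$ can be realized, whatever the underlying scheme.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite[Theorem~0.4.1]{K1}. In the same paper, see Lemma~1.1.3 for (a); 2.2.3, 3.4.2 and 3.5.2 for (b); 2.4.3, 3.3.1, 3.3.2 and 3.3.4 for (c); 3.3.3 for (d); and 3.3.5 for (e).
\end{proof}

\begin{defn} \label{D:trace}
A constructible \'etale $\Qbar_\ell$-sheaf $\calG$ on a scheme of finite type over $\FF_p$ is \emph{integral} if its Frobenius eigenvalues are algebraic integers.
A finite extension $L$ of $\QQ_p$ is \emph{adequate} for $\calG$ if it contains the coefficients of the characteristic polynomials, and if every lisse pullback of $\calG$ to a curve $C$ has a semisimple crystalline companion $\calF_C$ over $L$.
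Such fields exist by Theorem~\ref{T:known}(b,e), applied on a stratification.
We view $\calF_C$ as a $\QQ_p$-linear object. Its slopes are nonnegative, and its Frobenius traces are given by the \emph{trace function}
\[
f_\calG(x) = \Tr_{L/\QQ_p} \Tr(F_x, \calG) \in \ZZ_p.
\]
\end{defn}

\begin{theorem}[Deligne] \label{T:integral}
Higher direct images with compact support of integral sheaves are integral.
\end{theorem}
\begin{proof}
Combine \cite[Th\'eor\`eme~5.2.2]{sga7} with proper base change.
\end{proof}

\begin{theorem}[Hilbert irreducibility] \label{T:hilbert}
Let $V$ be smooth and connected of positive dimension over $\FF_p$, and let $G$ be a quotient of $\pi_1(V)$ with an open pro-$\ell$ subgroup (for instance, a finite quotient).
Given finitely many closed points of $V$, there is a curve $C \to V$, to which these points lift with the same residue fields, such that $\pi_1(C) \to G$ is surjective.
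\end{theorem}
\begin{proof}
See \cite[Theorem~2.15, Proposition~2.17]{drinfeld}.
\end{proof}

\subsection{Unit-root representations}

\begin{defn} \label{D:unit root}
Taking Frobenius-fixed vectors identifies convergent unit-root $F$-isocrystals with continuous $\QQ_p$-representations of $\pi_1$.
In Definition~\ref{D:trace}, let $C^{\ord}$ be the dense open subset of $C$ where $\calF_C$ has the largest number of unit eigenvalues.
Over $C^{\ord}$, the part of slope $0$ is a convergent subobject, and so defines a representation $\rho_C$ of $\pi_1(C^{\ord})$.
(See \cite[\S\S 3--4]{notes} for these facts.)
The eigenvalues of $\rho_C(F_x)$ are the unit eigenvalues of $F_x$.
Since the nonzero slopes are at least $1/\rank \calF_C$, we have $\Tr \rho_C(F_x) \equiv f_\calG(x) \pmod{p^N}$ for $x \in C^{\ord}(\FF_{p^d})$ and $d \geq N \rank \calF_C$.
\end{defn}

\begin{lemma} \label{L:fitting}
Let $\kappa$ be a field of characteristic $p$, let $1 \leq N \leq \infty$, and let $A$ be an $r \times r$ matrix over $W_N(\kappa^{\perf})$.
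Put $A^{(d)} = A\,\sigma(A) \cdots \sigma^{d-1}(A)$.
There exist a representation $\rho_A \colon G_\kappa \to \GL_e(W_N(\FF_p))$ and matrices $\bX, \bY$ over $W_N(\ol\kappa)$, of sizes $r \times e$ and $e \times r$, such that for $g \in G_\kappa$,
\[
A\,\sigma(\bX) = \bX, \quad \bY A = \sigma(\bY), \quad \bY\bX = 1, \quad g(\bX) = \bX \rho_A(g), \quad g(\bY) = \rho_A(g)^{-1} \bY.
\]
If $N$ is finite, then moreover $A^{(d)} = \bX\,\sigma^d(\bY)$ for $d \geq rN$.
\end{lemma}
\begin{proof}
For finite $N$, Fitting's lemma splits $W_N(\ol\kappa)^r$ into a summand on which $A\sigma$ is bijective and one killed by $(A\sigma)^{rN}$.
By Lang's theorem, the first has a basis of fixed vectors. Let these be the columns of $\bX$, and let $\bY$ be the projection.
For $N = \infty$, pass to the limit.
\end{proof}

\begin{remark}
Suppose that $N$ is finite, $A$ is defined on a variety $V$ over a finite field, and $\bX, \bY$ are defined on the perfection of a finite \'etale Galois cover of $V$.
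For $x \in V(\FF_{p^d})$ with $d \geq rN$, and $x'$ a geometric point of the cover above $x$, we get
\begin{equation} \label{eq:fitting}
A^{(d)}(x) = \bX(x')\, \rho_A(F_x)\, \bY(x').
\end{equation}
\end{remark}

\begin{theorem}[Tsuzuki, D'Addezio] \label{T:minimal}
Let $\calM$ be an irreducible overconvergent $F$-isocrystal with constant Newton polygon on a curve over a finite field.
The first step of its slope filtration is its only irreducible convergent subobject, and it determines $\calM$ up to isomorphism.
\end{theorem}
\begin{proof}
See \cite[Theorem~1.2.2, Corollary~1.1.4]{daddezio}, or \cite{tsuzuki}.
\end{proof}

\section{Uniformities on curves}

The goal of this section is to take limits of the companions on a family of curves.

\subsection{Lattices}

\begin{hypothesis} \label{H:lattice}
Let $\kappa$ be a finite field, let $Y$ be a torsor under a finite group $\Gamma$ over a dense open subset of $\AAA^1_\kappa$, and let $\ol Y = Y \cup Z$ be its smooth compactification.
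Since $\Gamma$ permutes the geometric components of $\ol Y$ transitively, we may compute the genus $g_Y$, the degree of $Z$, and the Harder--Narasimhan (HN) slopes of equivariant bundles on any one of them. Put $c = 2g_Y + \deg Z$.

Let $\calF$ be an overconvergent $F$-isocrystal on $Y/\Gamma$ of rank $r$, with nonnegative slopes, which is docile on $Y$.
Lift $(\ol Y, Z)$ to $(\mathfrak Y, \mathfrak Z)$ over $W(\kappa)$.
By \cite[Theorem~6.4.5]{semistable}, $\calF$ extends to a log $F$-isocrystal on $\ol Y$. This gives a vector bundle on $\mathfrak Y[1/p]$ carrying a logarithmic connection with nilpotent residues.
A \emph{lattice} is an extension of this bundle to a bundle $M$ on $\mathfrak Y$ which is stable under the connection (and so is a log crystal \cite[Theorem~6.2]{kato}), under Frobenius, and under $\Gamma$. We write $\ol M = M/pM$.
\end{hypothesis}

The following is a variant of the bound in \cite[\S 5.3]{K2}; the method is Langton's \cite{langton}.

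\begin{lemma} \label{L:lattice}
There is a lattice $M$ such that the HN slopes of $\ol M$ lie in $[-r^2c, rc]$.
\end{lemma}
\begin{proof}
Over the Cohen ring of $\kappa(t)$, the operator $d/dt$ on $\calF$ is topologically nilpotent, and $\varphi$ is power-bounded because the slopes are nonnegative.
Take a lattice over this ring which is stable under $d/dt$, and form the span of its images under the powers of $\varphi$.
The result is stable under both operators. Its pullback determines a reflexive, hence locally free, sheaf on $\mathfrak Y$; so lattices exist.
In characteristic $0$, a bundle with a logarithmic connection with nilpotent residues has degree $0$. Hence $\deg \ol M = 0$ for every lattice.
We may thus choose $M$ with minimal HN polygon, and it suffices to show that its HN slopes are at most $rc$.

If not, then some interval $(jc, (j+1)c]$ with $0 \leq j < r$ contains no slope.
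Let $H \neq 0$ be the step of the HN filtration with slopes above this interval. It is stable under $\Gamma$.
The map $H \to (\ol M/H) \otimes \Omega^1(Z)$ induced by the connection vanishes by comparison of slopes.
Over $\ol\kappa$, the twist of $H$ by a line bundle of degree $-jc-1$ has slopes greater than $2g_Y$, and so is globally generated.
Hence the Frobenius pullback of $H$ has slopes at least $p(jc+1)$, and maps to zero in $\ol M/H$.
The preimage $M' \subset M$ of $H$ is therefore a lattice, and we have an exact sequence
\[
0 \to \ol M/H \xrightarrow{\;p\;} \ol{M'} \to H \to 0.
\]
The polygon of $\ol{M'}$ lies on or below that of $\ol M$, so the two are equal.
Let $H'$ be the corresponding step for $\ol{M'}$.
The additive function $\deg - (j+1)c \rank$ is negative on nonzero subsheaves of $\ol M/H$, and among subsheaves of $H$ it is largest only at $H$.
It has the same value at $H'$ and $H$, so $H' \to H$ is an isomorphism.
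Thus $p \colon M/M' \to M'/M''$ is an isomorphism, where $M''$ is the preimage of $H'$.

Iterating gives lattices $M^{(i)}$ such that the quotients $M/M^{(i)}$ form a compatible system of vector bundles modulo $p^i$.
Their limit is a quotient bundle of $M$ which inherits the connection and reduces to $\ol M/H$.
It has negative degree, a contradiction.
\end{proof}

\subsection{Limits of companions}

\begin{notation}
Fix a nonprincipal ultrafilter on the positive integers, to which the words ``almost all'' will refer.
Given finite fields $k_i$, let $\Omega_0$ be their ultraproduct.
This perfect field is the direct limit of the rings $\prod_{i \in J} k_i$ for $J$ in the ultrafilter.
Hence data of finite presentation over $W_N(\Omega_0)$ have components over $W_N(k_i)$ for almost all $i$; we mark these with a subscript $i$.
\end{notation}

\begin{prop} \label{P:limit}
Let $S$ be affine of finite type over $\FF_p$, let $\calG$ be an integral sheaf on $\AAA^1 \times S$ with adequate field $L$, and let $s_i \in S(k_i)$.
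Let $r$ be $[L:\QQ_p]$ times the generic rank of the pullback of $\calG$ to $\AAA^1_{\Omega_0}$.
Then there exist a monic $h \in W(\Omega_0)[t]$ and an $r \times r$ matrix $A$ over $W(\Omega_0)[t,h^{-1}]^\dagger$, the Frobenius matrix of an $F$-isocrystal, with the following property.
For each $N$, for almost all $i$, we have
\begin{equation} \label{eq:limit}
f_\calG(x,s_i) \equiv \Tr A_i^{(d)}([x]) \pmod{p^N}
\end{equation}
whenever $\FF_{p^d} \supseteq k_i$ and $x \in \FF_{p^d}$ is not a root of $h_i$ modulo $p$.
\end{prop}
\begin{proof}
We freely discard sets of indices outside the ultrafilter, and put $\Pi = \prod k_i$.
Replacing $S$ by a locally closed subscheme, we may assume that $S$ is smooth and irreducible, that $\Spec \Omega_0$ maps to its generic point, and that $\calG$ is lisse away from the zeros of a monic polynomial. Let $h \in W(\Pi)[t]$ be a monic lift of this polynomial.
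Choose a torsor $Y$, under a finite group $\Gamma$, which trivializes a lattice in $\calG$ modulo $2\ell$.
The local monodromy of $\calG$ on the fiber $Y_i$ over $s_i$ is quasi-unipotent and trivial modulo $2\ell$, hence unipotent.
Since $\Omega_0$ is perfect, $Y_{\Omega_0}$ has a smooth compactification with \'etale boundary.
Spread it out over $\Pi$, together with the action of $\Gamma$, and lift the pair to a formal pair $(\mathfrak Y, \mathfrak Z)$ over $W(\Pi)$; for curves there is no obstruction.

By Theorem~\ref{T:known}(c), Lemma~\ref{L:lattice} applies to the companion on the $i$-th fiber, and gives a lattice $M_i$.
By Riemann--Roch, there are integers $a,m$ independent of $i$ such that $M_i$ is a quotient of $\calO(-m\mathfrak Z_i)^{a}$.
By Theorem~\ref{T:known}(a), the sum $b$ of the Frobenius slopes of $M_i$ is also independent of $i$; and $p^b \varphi_i^{-1}$ is a morphism of crystals.

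For any quasicompact separated scheme $T$ over $W_N(\Pi)$, we have
\[
T(W_N(\Pi)) = \textstyle\prod_i T(W_N(k_i)):
\]
cover $T$ by finitely many affines and partition the indices accordingly.
Apply this for all $N$, first to the locally free locus of a Quot scheme, then to the scheme of connections on the resulting bundle, and then to schemes of horizontal morphisms.
We find that the $M_i$ are the components of a bundle with logarithmic connection on $\mathfrak Y$.
It is a log crystal, since the $r$-th power of its $p$-curvature vanishes.
The maps $\varphi_i$ and $p^b \varphi_i^{-1}$ and the action of $\Gamma$ assemble in the same way.

Over $\Omega_0$ we obtain a $\Gamma$-equivariant log $F$-crystal.
It defines an overconvergent $F$-isocrystal on $Y_{\Omega_0}$ \cite{lestum-trihan}, and both this isocrystal and the crystal on $Y_\Pi$ descend along $\Gamma$.
On the $p$-adic completion of $W(\Omega_0)[t,h^{-1}]$, the descended crystal is a free module, and by density it has a basis of overconvergent sections.
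Let $A$ be the matrix of $\varphi$ in this basis.
Modulo $p^N$, the basis has components for almost all $i$, and \eqref{eq:limit} expresses the trace of $\varphi^d$ at a Teichm\"uller point.
\end{proof}

\section{Trace functions and the unit-root representation} \label{sec:trace}

In this section we show that the unit eigenvalues of an \'etale coefficient come from a $p$-adic Galois representation.

\subsection{Setup}

\begin{hypothesis} \label{H:main}
Throughout \S\S\ref{sec:trace}--\ref{sec:over}, let $U$ be a dense open subscheme of $\GG_m^n$ over $\FF_p$, where $n \geq 1$, and let $K = \FF_p(z_1,\dots,z_n)$ be its function field.
Let $\calE$ be an irreducible integral lisse sheaf on $U$, at least one of whose Frobenius eigenvalues is a unit in $\Qbar_p$.
Fix an adequate field $L$, put $r = [L:\QQ_p] \rank \calE$, and let $f = f_\calE$, extended by zero.
\end{hypothesis}

\begin{defn}
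Fix $N$ and put $\Lambda = W_N(\FF_Q)$.
The \emph{length} of a matrix over $\Lambda$ is the length of the span of its columns, or equivalently of its rows.
For $\phi \colon (\FF_Q^\times)^n \to \Lambda$ and $\alpha \in \ZZ^n$, put $\hat\phi(\alpha) = \sum_z \phi(z) [z]^{-\alpha}$.
For $0 \leq m \leq d$, the $m$-th \emph{Hankel matrix} of $\phi$ is
\[
\bigl(\hat\phi(\alpha + p^m \beta)\bigr), \qquad \alpha \in [0,p^m)^n, \quad \beta \in [0,p^{d-m})^n.
\]
The \emph{width} of $\phi$ is the largest length of its Hankel matrices.
If $\phi$ has values in $\ZZ_p$, its width modulo $p^N$ equals that of $p^j \phi$ modulo $p^{N+j}$.
In this section, ``bounded'' means bounded independently of $d$, of $m$, and of any parameters in $\FF_Q$; the bound may depend on $N$.
\end{defn}

\begin{lemma} \label{L:one variable}
Let $S$ be affine of finite type over $\FF_p$, and let $Y \to U \times \GG_m \times S$ be separated of finite type.
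For $s \in S(\FF_Q)$, let $\phi_s(t)$ be the sum of $f$ over the $\FF_Q$-points of $Y$ above $(t,s)$.
Then $\phi_s$ has bounded width modulo $p^N$.
\end{lemma}
\begin{proof}
By Theorem~\ref{T:integral}, the higher direct images with compact support of $\calE|_Y$ on $\AAA^1 \times S$ are integral.
If $L' \supseteq L$ is adequate for all of them, then $[L':L]\phi_s$ is the alternating sum of their trace functions, by the trace formula.
It thus suffices to treat $\phi_s(t) = f_\calG(t,s)$ for an integral sheaf $\calG$.

Suppose that $\phi_{s_i}$ has width at least $i$, and apply Proposition~\ref{P:limit}.
Multiply $A$ by $\sigma(h)^j/h^j$, where $j$ is a large multiple of $p^N$.
This preserves \eqref{eq:limit}. As the factor is $h^{(p-1)j}$ modulo $p^N$, the entries of $A_i$ become polynomials, of degree at most some $c$ independent of $i$.
Now cut the product $A_i^{(d)}$ after $m$ factors.
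For almost all $i$, this writes $\phi_{s_i}$ as a sum of at most $\deg h$ functions supported at one point, and of $r^2$ functions of the form
\[
\Bigl(\sum_{0 \leq j \leq cp^m} v_j [t]^j\Bigr) \Bigl(\sum_{0 \leq j \leq cp^{d-m}} w_j [t]^{p^m j}\Bigr).
\]
For a function of the first kind, the $m$-th Hankel matrix is a column times a row.
For one of the second kind, its $(\alpha,\beta)$ entry is
\[
(Q-1) \sum_{l,l'} v_{\alpha - l + l'p^m}\, w_{\beta - l' + lp^{d-m}},
\]
where only integers $l,l'$ bounded in terms of $c$ contribute; each pair contributes a column times a row.
So the widths are bounded for almost all $i$, a contradiction.
\end{proof}

\subsection{Two lemmas on lengths}

The first lemma is a rough form, over $\Lambda$, of a result of Flanders on spaces of matrices of bounded rank \cite{flanders}.

\begin{lemma} \label{L:linear}
Let $\mathfrak A$ be an additive group of matrices over $\Lambda$, each of length at most $c$.
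Then every $\Lambda$-linear combination of elements of $\mathfrak A$ has length at most $2c^2$.
\end{lemma}
\begin{proof}
For as long as possible, choose $A_1, A_2, \ldots \in \mathfrak A$ such that $A_j(K_j) \not\subseteq I_j$, where $K_j = \bigcap_{i<j} \ker A_i$ and $I_j = \sum_{i<j} \im A_i$.
Say the process stops after $l$ steps. Then every linear combination maps $K_{l+1}$ into $I_{l+1}$, and so has length at most $2lc$.
It remains to show that $l \leq c$.

Let $\lambda_j(B)$ be the length of the image of $K_j$ under $B$, modulo $I_j$.
Both $\lambda_j(B)$ and $\lambda_j(B + A_j)$ are at least $\lambda_{j+1}(B) = \lambda_{j+1}(B+A_j)$.
Suppose that equality holds for both, and let $v \in K_j$.
The first equality gives $v' \in K_{j+1}$ with $B(v-v') \in I_j$. Then $(B+A_j)(v-v')$ is congruent modulo $I_j$ to $A_j v \in I_{j+1}$.
The second equality now forces $A_j v \in I_j$, contrary to the choice of $A_j$.
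So one of the inequalities is strict. By descending induction on $j$, some $B \in \mathfrak A$ has $\lambda_1(B) \geq l$.
\end{proof}

By a \emph{line} in $(\FF_Q^\times)^n$ we mean a subset obtained by fixing all coordinates but one.

\begin{lemma} \label{L:lines}
Let $H(a)$ be a polynomial in $[a_1],\dots,[a_n]$ of total degree less than $(Q-1)/2$, with coefficients in a $\Lambda$-module.
Suppose that its values on each line span a module of length at most $c$.
Then its coefficients span a module of length bounded in terms of $n,N,c$.
\end{lemma}
\begin{proof}
Choose positive integers $j_1,\dots,j_n$ in turn so that $j_l \geq 2nc\, j_1 \cdots j_{l-1}$.
Pick elements $a_l$ and $\xi_{l,1},\dots,\xi_{l,j_l}$ of $\FF_Q^\times$, for $1 \leq l \leq n$, independently and uniformly at random.
Among any list of values of $H$ on a line, at most $c$ lie outside the span of the others.
By symmetry, for given $l$ and $i_1,\dots,i_{l-1}$, the statement
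\[
H(\xi_{1,i_1},\dots,\xi_{l-1,i_{l-1}},a_l,\dots,a_n) \in \sum_{i} \Lambda\, H(\xi_{1,i_1},\dots,\xi_{l-1,i_{l-1}},\xi_{l,i},a_{l+1},\dots,a_n)
\]
fails with probability less than $c/j_l$. So with probability at least $1/2$, all of these statements hold.
In that case $H(a)$ lies in the span $M$ of the $j_1 \cdots j_n$ values $H(\xi_{1,i_1},\dots,\xi_{n,i_n})$.

Fix the $\xi_{l,i}$ so that $H(a) \in M$ for at least half of all $a$.
If the coefficients of $H$ spanned a nonzero module modulo $M$, we could map that module onto $\FF_Q$.
This would give a nonzero polynomial of degree less than $(Q-1)/2$ vanishing on half of $(\FF_Q^\times)^n$, against the Schwartz--Zippel bound.
\end{proof}

\subsection{Width in several variables}

\begin{prop} \label{P:width}
For each $N$, the function $f$ on $(\FF_Q^\times)^n$ has bounded width modulo $p^N$.
\end{prop}
\begin{proof}
The $m$-th Hankel matrix has bounded length if $m$ or $d-m$ is bounded.
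So we may assume that $m, d-m \geq N$ and that $np^m, np^{d-m} < (Q-1)/2$.
For $a,b \in (\FF_Q^\times)^n$, put
\[
H(a,b) = \sum_{\alpha,\beta} \hat f(\alpha + p^m\beta)\, [a]^\alpha [b]^{p^m \beta}.
\]
Insert the definition of $\hat f$ and sum the geometric series.
The terms in which $z_i = a_i$ or $z_i = b_i$ for some $i$ are divisible by $p^m$ or $p^{d-m}$, and so vanish. Summing over the other $z \in U(\FF_Q)$, we find
\begin{equation} \label{eq:kernel}
H(a,b) = \sum_z f(z)\, \sigma^m(u)\, u^{-1}, \qquad u = \prod_{i=1}^n \frac{1 - [a_i/z_i]}{1 - [b_i/z_i]} \in \Lambda^\times.
\end{equation}
The point is that $u$ is given by a morphism to the scheme $W_N$ which depends on neither $m$ nor $d$.

Choose indices $i,j$, set $a_i = b_j = t$, and fix the other coordinates of $a$ and $b$.
For additive maps $\lambda, \lambda' \colon \Lambda \to \Lambda$, put
\[
\phi_{\lambda,\lambda'}(t) = \sum_z f(z)\, \lambda(u)\, \lambda'(u^{-1}).
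\]
We claim that these functions have bounded width.
Suppose first that $\lambda = \Tr(w\,\cdot\,)$ and $\lambda' = \Tr(w'\,\cdot\,)$, where $w,w' \in \Lambda$ and $\Tr \colon \Lambda \to \ZZ/p^N\ZZ$ is the trace.
Given $y_0, y_0' \in \Lambda$, the equations
\[
\sigma(y) - y = wu - y_0, \qquad \sigma(y') - y' = w'u^{-1} - y_0'
\]
have $p^{2N}$ solutions in $\Lambda^2$ if $\lambda(u) = \Tr(y_0)$ and $\lambda'(u^{-1}) = \Tr(y'_0)$, and none otherwise.
Apply Lemma~\ref{L:one variable} modulo $p^{3N}$ to the scheme they define, the parameters being $w,w',y_0,y_0'$ and the fixed coordinates.
It shows that the sum of $f(z)$ over each of the $p^{2N}$ level sets of $(\lambda(u),\lambda'(u^{-1}))$ has bounded width modulo $p^N$. Hence so does $\phi_{\lambda,\lambda'}$.
The maps $\Tr(w\,\cdot\,)$ form an additive group which spans $\Hom_\ZZ(\Lambda,\Lambda)$ over $\Lambda$.
The claim thus follows from Lemma~\ref{L:linear}, applied first in $\lambda$ and then in $\lambda'$.

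Take $\lambda = \sigma^m$ and $\lambda' = \mathrm{id}$. By \eqref{eq:kernel}, $\phi_{\lambda,\lambda'}$ is the restriction of $H$ to $a_i = b_j = t$.
Apart from two corner entries, its $m$-th Hankel matrix is $Q-1$ times the matrix of coefficients of $H$ as a polynomial in $[a_i]$ and $[b_j]^{p^m}$.
Consequently, the matrix of values of $H$ on any product of two lines has bounded length.
Now apply Lemma~\ref{L:lines} in the variables $b^{p^m}$, with values in the functions on a fixed line in $a$.
It shows that the functions $H(a,\cdot\,)$, for $a$ on that line, span a module of bounded length.
A second application, in the variables $a$, bounds the span of the rows of the Hankel matrix of $f$.
\end{proof}

\subsection{Automata}

An \emph{automaton} on a finite alphabet $\Sigma$ is a finite set of states, with an initial state and a self-map for each letter.
The map $\zeta$ in the next proof imitates the central element of an algebra of linear growth \cite{ssw}.

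\begin{lemma} \label{L:automaton}
For each $d$, let $\phi_d$ be a function on $\Sigma^d$ which is invariant under cyclic rotation.
Suppose that for all $m \leq d$, the matrix $(\phi_d(vw))_{v \in \Sigma^m, w \in \Sigma^{d-m}}$ has at most $c$ distinct rows.
Then there is an automaton such that $\phi_d(w)$ depends only on $d$ and the state reached by reading $w$.
\end{lemma}
\begin{proof}
It suffices to find, for each large $d$, an automaton with a bounded number of states; there are finitely many of these, and we may take their product.

For $m \leq d$, let $S_m$ be the set of words of length $m$ modulo equality of rows.
By invariance under rotation, adding a letter on either side gives a map $S_m \to S_{m+1}$.
The diagrams formed by these maps fall into boundedly many isomorphism classes.
So there are bounded $m,e \geq 1$ and bijections $\tau \colon S_m \to S_{m+e}$ and $S_{m+1} \to S_{m+e+1}$ compatible with adding letters.
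In particular, if $av = v'a'$ for letters $a,a'$ and words $v,v'$ of length $m$, then $a\tau(v) = \tau(v')a'$ in $S_{m+e+1}$.

Put $l = m+e+1$. Let $\approx$ be the equivalence relation on all words generated by replacing a factor of length $j \leq l$ by another with the same class in $S_j$. The function $\phi_d$ respects $\approx$.
For a word $w$ of length at least $3l$, define $\zeta(w)$ by replacing some factor $v$ of length $m$ with $\tau(v)$.
By the previous paragraph, the class of $\zeta(w)$ does not depend on the position of $v$.
It therefore depends only on the class of $w$, since we may take $v$ disjoint from any given factor of length at most $l$.
Moreover $\zeta(wa) \approx \zeta(w)a$, and every word of length $3l+e$ is equivalent to $\zeta(w)$ for some $w$ of length $3l$.

Take as states the words of length less than $3l+e$, starting from the empty word.
On reading a letter, append it; if the result has length $3l+e$, replace it by a chosen preimage under $\zeta$.
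If reading $w$ leads to the state $v$, then by induction $w \approx \zeta^j(v)$, where $j$ is determined by the lengths of $w$ and $v$.
\end{proof}

\begin{prop} \label{P:class function}
For each $N$, there exist a dense open $V_N \subseteq U$ and a finite quotient $G$ of $\pi_1(V_N)$ such that for large $d$ and $x \in V_N(\FF_{p^d})$, the value of $f(x)$ modulo $p^N$ depends only on $d$ and the class of $F_x$ in $G$.
\end{prop}
\begin{proof}
Identify $[0,Q)^n$ with $\Sigma^d$, where $\Sigma = \{0,\dots,p-1\}^n$, by expansion in base $p$.
Since $f$ is $\ZZ_p$-valued and $f(z^p) = f(z)$, we have $\sigma(\hat f(\alpha)) = \hat f(p\alpha) = \hat f(\alpha)$.
So $\hat f$ has values in $\ZZ/p^N\ZZ$ and is invariant under rotation.
By Proposition~\ref{P:width}, Lemma~\ref{L:automaton} applies to it.
Enlarge the automaton so that it also records which coordinates have had a nonzero digit.
Let $B_a$ be the transition matrix of $a \in \Sigma$, and put $B = \sum_a [z]^a B_a$.
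Fourier inversion gives
\[
f(x) \equiv (Q-1)^{-n} \sum_{\alpha \in [1,Q)^n} \hat f(\alpha) [x]^\alpha = \lambda\, B^{(d)}(x)\, \mu_d \pmod{p^N},
\]
where $\lambda$ is a fixed row vector and $\mu_d$ is a column vector, both over $\ZZ/p^N\ZZ$.

Apply Lemma~\ref{L:fitting} to $B$.
Choose $V_N$ and a connected finite \'etale Galois cover, with group $G$, on whose perfection $\bX$ and $\bY$ are defined.
By \eqref{eq:fitting}, for large $d$ the class of $f(x)$ is the value at $x'$ of $\lambda \bX \rho_B(F_x) \bY \mu_d$.
There are only finitely many functions $\lambda \bX \rho_B(g) \bY \mu - c$, with $g \in G$ and with $\mu, c$ over $\ZZ/p^N\ZZ$.
After shrinking $V_N$, each of them vanishes either everywhere or nowhere. This proves the claim.
\end{proof}

\begin{cor} \label{C:rho}
There is a continuous function $\chi \colon G_K \to \ZZ_p$ with the following properties.
\begin{enumerate}
\item[(a)] For each $N$, the reduction of $\chi$ modulo $p^N$ factors through $\pi_1(V_N)$, and $\chi(F_x) \equiv f(x) \pmod{p^N}$ for all large $d$ and all $x \in V_N(\FF_{p^d})$.
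\item[(b)] A positive multiple of $\chi$ is the character of a continuous semisimple $\QQ_p$-representation $\rho$ of $G_K$.
\end{enumerate}
\end{cor}
\begin{proof}
Fix $N$, and let $G'$ be the image of $\pi_1(V_N)$ in $G \times \widehat\ZZ$, where $\widehat\ZZ = G_{\FF_p}$.
By Theorem~\ref{T:hilbert}, there is a curve $C \to V_N$ through points of coprime degrees such that $\pi_1(C)$ and $G'$ have the same image in $G \times \ZZ/(\#G)$.
The image of $\pi_1(C)$ in $G'$ surjects onto $\widehat\ZZ$, so it contains $1 \times (\#G)\widehat\ZZ$; hence it equals $G'$.

By Chebotarev, any two elements of $\pi_1(C^{\ord})$ with the same image in $\widehat\ZZ$ are approximated by Frobenius elements of points over one large field $\FF_{p^d}$.
So Proposition~\ref{P:class function} and Definition~\ref{D:unit root} show that $\Tr \rho_C$ modulo $p^N$ factors through a function $\chi_N$ on $G'$.
For large $d$, every $x \in V_N(\FF_{p^d})$ has the same class in $G$ as some point of $C^{\ord}(\FF_{p^d})$; hence $\chi_N$ satisfies (a).
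Property (a) makes the $\chi_N$ compatible, and we let $\chi$ be their limit.

The dimension of $\rho_C$ is at most $r$ and is congruent to $\chi(1)$ modulo $p^N$, so it is a constant $e$ for large $N$.
Each identity defining a pseudocharacter of dimension $e$ then holds for $\chi$ modulo every $p^N$.
By \cite[Theorem~1]{taylor}, $\chi$ is the character of a continuous semisimple representation over a finite extension of $\QQ_p$. Restrict scalars to obtain $\rho$.
\end{proof}

\section{Overconvergence from a generic curve} \label{sec:over}

We now construct an overconvergent $F$-isocrystal which contains a nonzero subquotient of $\rho$.

\subsection{The generic curve}

\begin{notation}
Let $S$ be the affine space of $n$-tuples of polynomials $P_i(T) = \sum_{j=0}^r a_{ij} T^j$.
Choose a sequence of closed points of $S$ such that each proper closed subset contains only finitely many terms.
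Apply Proposition~\ref{P:limit} to these points and to the pullback of $\calE$, extended by zero, along the evaluation map $\AAA^1 \times S \to \AAA^n$.
We obtain an $r \times r$ matrix $A$, and a point $P \in S(\Omega_0)$ whose coordinates $a_{ij}$ are algebraically independent over $\FF_p$.

Let $\Omega$ be an algebraic closure of $\Omega_0$, and put $\calK = \Omega(t)$.
Embed $K$ in $\calK$ by $z = P(t)$, and extend this to $\ol K \subset \ol\calK$.
View $A$ as a matrix over $W(\calK^{\perf})$ via $t \mapsto [t]$, and let $\rho_A, \bX, \bY$ be as in Lemma~\ref{L:fitting}, with $N = \infty$.

Call a closed point of $U$ \emph{ordinary} if $\calE$ has the largest possible number of unit eigenvalues there.
On a curve through an ordinary point, all but finitely many points are ordinary; so by Theorem~\ref{T:hilbert}, the ordinary points are Zariski dense.
\end{notation}

\begin{prop} \label{P:rho}
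The representation $\rho$ has the following properties.
\begin{enumerate}
\item[(a)] Its restriction to $G_\calK$ is a multiple of the semisimplification of $\rho_A \otimes \QQ_p$.
\item[(b)] It factors through $\pi_1(V)$ for some dense affine open $V \subseteq U$.
\item[(c)] For any curve $C \to V$ through an ordinary point, $\chi$ restricts to $\Tr \rho_C$. In particular, $\rho \neq 0$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $N$. Choose a finite \'etale Galois cover of a dense open subset of $P^{-1}(V_N) \subset \AAA^1_{\Omega_0}$ such that, modulo $p^N$, the function $\chi$ factors through its group and $\bX,\bY$ are defined on its perfection.
These data have components for almost all $i$, with the same geometric monodromy group.
On such a component, \eqref{eq:fitting}, \eqref{eq:limit} and Corollary~\ref{C:rho}(a) show that $\Tr \rho_A \equiv \chi$ on Frobenius elements of large degree.
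By Chebotarev, the congruence holds on the geometric monodromy group. Hence $\chi = \Tr \rho_A$ on $G_\calK$.
The image of $G_\calK$ in the Galois group of $\FF_p(a_{ij},t)$ is normal, and this field is purely transcendental over $K$.
So $\rho$ remains semisimple on $G_\calK$, which proves (a).

As in Definition~\ref{D:unit root}, $\rho_A$ is unramified at all but finitely many points of $\AAA^1_\Omega$.
Each prime divisor of $\AAA^n$ meets the curve $P$, and does so only at its generic point: otherwise the $a_{ij}$ would have transcendence degree at most $nr + 1 + (n-2)$.
Being unramified along a divisor may be checked after smooth base change, and after extending the field of constants (even inseparably, by topological invariance of the \'etale site).
So by (a), $\rho$ ramifies along only finitely many divisors. Now (b) follows from purity of the branch locus.

Let $x \in V(\FF_Q)$ be ordinary. For each $N$, choose a curve $C' \to V$ through $x$ which meets $V_N$.
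By Corollary~\ref{C:rho}(a) and Chebotarev, $\chi \equiv \Tr \rho_{C'} \pmod{p^N}$ on $\pi_1(C^{\prime\,\ord})$.
Since $\Tr \rho_{C'}(F_x)$ depends only on $x$, it equals $\chi(F_x)$. Applying this to the points of $C^{\ord}$ gives (c).
\end{proof}

\subsection{Periods}

\begin{defn}
For $Z$ an effective divisor on $\PP^1_\Omega$ and $\beta \geq 0$, an element of $\ol\calK$ is \emph{bounded by $\beta Z$} if its divisor of poles is at most the pullback of $\beta Z$.
Since the addition law for digits is homogeneous of degree $1$, a bound on the first $N$ digits of Witt vectors is preserved by sums. Such bounds add in products, and $\sigma$ multiplies them by $p$.

Let $W^\dagger \subset W(\ol\calK)[1/p]$ be the ring of elements $p^{-j} \sum_i p^i [y_i]$ such that for some $Z$, each $y_i$ is bounded by $(i+1)Z$.
Let $\calB$ be its ring of $G_\calK$-invariants.
The entries of $A$ lie in $\calB$, because modulo $p^N$ they are polynomials of degree $O(N)$ in $t$ and $h^{-1}$.

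Let $\widetilde V$ be the universal cover of $V$ inside $\ol K$, and put $\widetilde R = W(\calO(\widetilde V)^{\perf})$.
A \emph{period} is a $G_K$-equivariant $\QQ_p$-linear map $\lambda \colon \rho \to \widetilde R[1/p]$ with values in $W^\dagger$.
Composition with $\sigma$ permutes the periods.
\end{defn}

\begin{lemma} \label{L:periods}
No nonzero vector of $\rho$ is killed by all periods.
\end{lemma}
\begin{proof}
Choose a basis of $\rho$ spanning a stable lattice, and let $Z$ be the complement of $P^{-1}(V)$.
Any element of $\widetilde R/p^N$ acquires digits bounded by $Z$ after applying a high power of $\sigma^{-1}$.
We construct compatible square matrices $\Psi_N$ over $\widetilde R/p^N$, with digits bounded by $NZ$, such that $g(\Psi_N) = \Psi_N \rho(g)$ and $\det \Psi_1 \neq 0$. The rows of the limit are then the required periods.

For $\Psi_1$, use Hilbert's Theorem 90, clear denominators, and apply a power of $\sigma^{-1}$.
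Given $\Psi_N$, let $\Psi$ be its lift modulo $p^{N+1}$ with last digit zero.
Choose a finite \'etale Galois cover of $V$, with group $G$, which trivializes $\rho$ modulo $p^{N+1}$.
The Witt vectors of length $N+1$ of its perfection contain an element $w$ of trace $1$, and we may assume that $w$ has digits bounded by $Z$.
Put $\Psi_{N+1} = \sum_{g \in G} g(w\Psi) \rho(g)^{-1}$.
\end{proof}

The next lemma rests on the estimate behind de Jong's reverse slope filtration \cite{dejong}.

\begin{lemma} \label{L:on curve}
There exist a nonzero $\xi \in \rho$ and a column vector $x \in W(\ol\calK)^r$ with $A\sigma(x) = x$, such that $\lambda(\xi) \in \calB x_1 + \cdots + \calB x_r$ for every period $\lambda$.
\end{lemma}
\begin{proof}
At any place of $\ol\calK$, let $y$ and $a$ be the largest pole orders among the first $N$ digits of the entries of $\bY$ and of $A$.
The equation $\sigma(\bY) = \bY A$ gives $py \leq y + a$. Hence $\bY$ has entries in $W^\dagger$.

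By Proposition~\ref{P:rho}, there is a nonzero $G_\calK$-equivariant map $\pi \colon \rho_A \to \rho$.
Choose $\xi'$ with $\xi = \pi(\xi') \neq 0$, and put $x = \bX \xi'$.
For a period $\lambda$, the composite $\lambda\pi$ is a row vector $w$ over $W^\dagger$ with $g(w) = w\rho_A(g)$.
So $w\bY$ has entries in $\calB$, and $\lambda(\xi) = w\xi' = (w\bY) x$.
\end{proof}

\subsection{Substitutions}

To move the curve, we need small automorphisms of perfect rings. We obtain them by tilting.

\begin{defn}
Let $\calO$ be the $p$-adic completion of $\ZZ_p[\mu_{p^\infty}]$.
Sending $(1+\varpi)^{1/p^{j}}$ to compatible roots of unity of order $p^{j+1}$ identifies $\FF_p[\varpi^{1/p^\infty}]/(\varpi^{p-1})$ with $\calO/p$.
For new variables $u = (u_1,\dots,u_n)$, put
\[
D = W(\FF_p[u]^{\perf}) \widehat\otimes_{\ZZ_p} \calO, \qquad \calW = W(\ol\calK) \widehat\otimes_{\ZZ_p} D.
\]
Let $\calW^\flat$ be the $\varpi$-adic completion of $\ol\calK[u,\varpi]^{\perf}$, so that $\calW/p = \calW^\flat/\varpi^{p-1}$.
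We have the usual multiplicative map $\sharp \colon \calW^\flat \to \calW$, where $y^\sharp$ is the limit of the $p^j$-th powers of lifts of $y^{1/p^j}$.
It extends the Teichm\"uller map, and $(\varpi^\sharp)^{p-1} \in p\calO^\times$.
The element $\epsilon = (1+\varpi)^p$ satisfies $\epsilon^\sharp = 1$.

Elements of $\calW^\flat$ and $\calW$ have unique expansions $\sum_\beta y_\beta \varpi^\beta$ and $\sum_\beta [y_\beta] (\varpi^\beta)^\sharp$. Here $y_\beta \in \ol\calK[u]^{\perf}$, and finitely many exponents $\beta \geq 0$ occur below any bound.
An element is \emph{small} if $y_0 = 0$.
Let $\calR_Z^\flat \subset \calW^\flat$ and $\calR_Z \subset \calW$ be the subsets where the coefficients of each $y_\beta$ lie in $\calK^{\perf}$ and are bounded by $\beta Z$.
Both are closed subrings, since carrying preserves bounds on poles and increases exponents.
As $\calR_Z^\flat$ is perfect, $\sharp$ maps it into $\calR_Z$.

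Put $\calC = \bigcup_Z \calR_Z[1/p]$; this ring contains $\calB$ and $D$. Let $\calC_0 \subset \calC$ be the subring of elements not involving $u$.
Call $y \in \calW^\flat$ \emph{moderate} if $\varpi y$ lies in some $\calR_Z^\flat$. The moderate elements form a ring containing $\calK$.
Note that a small element which is moderate (resp.\ lies in $\calC$) belongs to some $\calR_Z^\flat$ (resp.\ $\calR_Z$), as its exponents are bounded away from $0$.
\end{defn}

\begin{defn} \label{D:substitution}
Fix a transcendence basis of $\Omega$ over $\FF_p$ containing the $a_{ij}$, and let $\mathcal T$ be its union with $\{t\}$.
Suppose that we are given small moderate elements $\delta_y$ for $y \in \mathcal T$, all but finitely many of them zero.
By Hensel's lemma and extraction of $p$-th roots, the rule $y \mapsto y + \delta_y$ extends to a homomorphism $\theta \colon \ol\calK \to \calW^\flat$. It is given by Taylor series in $p$-power roots of the $\delta_y$, which on $\Omega$ have coefficients in $\Omega$.
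Extend $\theta$ to $\calW^\flat$ by fixing $u$ and $\varpi$.
It induces an endomorphism of the $D$-algebra $\calW$ which commutes with $\sharp$.
We call $\theta$ a \emph{substitution}.

A composite of substitutions is the identity modulo small elements.
By the uniqueness in Hensel's lemma, its restriction to $\ol K$, and hence to $W(\ol K)$, is determined by the images of $z_1,\dots,z_n$.
\end{defn}

\begin{lemma} \label{L:rings}
The rings above have the following properties.
\begin{enumerate}
\item[(a)] Each continuous $\ZZ_p$-linear map $\psi \colon D \to \QQ_p$ induces a $W(\ol\calK)$-linear map $\calW[1/p] \to W(\ol\calK)[1/p]$ which carries $\calC$ into $\calB$. These maps have no common kernel.
\item[(b)] The rings $\calC_0$ and $\calB$ are fields.
\item[(c)] Substitutions carry $\calC$ into itself.
\end{enumerate}
\end{lemma}
\begin{proof}
As a $D$-module, $\calR_Z$ is topologically generated by the elements $(y\varpi^\beta)^\sharp$ with $y \in \calK^{\perf}$ bounded by $\beta Z$.
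If $\psi(D) \subseteq \ZZ_p$, then $\psi$ maps the multiples of such an element into $p^{\lfloor \beta/(p-1) \rfloor}\ZZ_p \cdot [y]$.
So on $\psi(\calR_Z)$, the $i$-th digit is bounded by $(i+1)(p-1)Z$. Since $D$ is topologically free over $\ZZ_p$, this proves (a).

A nonzero element of $\calC_0$ has the form $[y] (\varpi^\beta)^\sharp (1-w)$ with $w \in \calC_0$ small.
The geometric series in $w$ converges in some $\calR_Z$, so $\calC_0$ is a field.
By (a), $\calB = \calC_0 \cap W(\ol\calK)[1/p]$, whence (b).

For a generator as above, some $p$-power of $y \varpi^\beta$ is a polynomial over $\Omega$ in the elements $y_j \varpi$, where the $y_j$ form a basis of $H^0(\PP^1_\Omega, \calO(Z))$.
So for (c), it suffices to show that $\theta(\Omega)$ lies in a single $\calR^\flat_{Z'}$ and that $\theta(\calK)$ is moderate.
The first statement holds once $\calR^\flat_{Z'}$ contains the $\delta_y$.
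For the second, let $c \in \Omega$. Then $\theta(t-c) = (t-c)(1-w)$ with $w$ small and moderate, so $\theta(t-c)^{\pm 1}$ is moderate.
\end{proof}

\begin{defn}
Let $R$ be the $p$-adically complete lift of $\calO(V)$ which is formally \'etale over $\ZZ_p[z]$, and let $R^{\ur}$ be the corresponding lift of $\calO(\widetilde V)$.
Embed these in $\widetilde R$ by $z_i \mapsto [z_i]$. Put $I = (\ZZ[1/p] \cap [0,1))^n$.
Since the $z_i$ form a $p$-basis, each $v \in \widetilde R[1/p]$ has a unique convergent expansion
\[
v = \sum_{\alpha \in I} v_\alpha [z]^\alpha, \qquad v_\alpha \in R^{\ur}[1/p].
\]
For $J \in \NN^n$, let $\partial^{[J]} = (J!)^{-1} (\partial/\partial z)^J$, an operator on $R^{\ur}$.
\end{defn}

One substitution suffices to recover all of these coefficients, by a variant of Tate's normalized traces.

\begin{lemma} \label{L:extract}
Let $\theta$ be a substitution with $\theta(z_i) = (1+\varpi u_i)^{p^m} z_i$ for all $i$.
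For each $\alpha \in I$ and $J \in \NN^n$, there is a map $\psi$ as in Lemma~\ref{L:rings}(a) such that
\[
\psi\bigl(\theta(\sigma^{-m} v)\bigr) = \sigma^{-m}\bigl([z]^{\alpha+J} \partial^{[J]} v_\alpha\bigr) \qquad \text{for all } v \in \widetilde R[1/p].
\]
\end{lemma}
\begin{proof}
Put $D' = W(\FF_p[s_1,\dots,s_n]^{\perf}) \widehat\otimes \calO$ and $\gamma_i = [1+s_i]$, and map $D'$ to $D$ by $s_i \mapsto \varpi u_i$. We have
\[
\theta(\sigma^{-m} v) = \sum_{\alpha,J} \sigma^{-m}\bigl([z]^{\alpha+J} \partial^{[J]} v_\alpha\bigr) \otimes \gamma^\alpha (\gamma-1)^J.
\]
Indeed, this is clear for $v = [z]^\alpha$. On $R^{\ur}$, both sides are ring homomorphisms which agree on $\ZZ_p[z]$ and agree modulo small elements, so they are equal by \'etaleness. The general case follows by multiplying and summing.

The elements $\gamma^\alpha(\gamma-1)^J$ form an orthonormal basis of $D'$ over $\calO$. Let $\psi'$ be the coordinate indexed by $(\alpha,J)$.
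Since $[s_i] \equiv \gamma_i - 1 \pmod p$, the element $\psi'([s]^\beta)$ has $p$-adic valuation at least $|\beta| - n - |J|$ for every $\beta \in \NN[1/p]^n$.
The image of $[s]^\beta$ in $D$ is $(\varpi^{|\beta|})^\sharp [u]^\beta$, and the first factor has valuation $|\beta|/(p-1) \leq |\beta|$.
As the $[s]^\beta$ and the $[u]^\beta$ are orthonormal bases of $D'$ and $D$, it follows that $\psi'$ extends to a continuous map $D \to \calO[1/p]$.
Compose this with a continuous linear retraction $\calO[1/p] \to \QQ_p$.
\end{proof}

\subsection{Finiteness} \label{subsec:finite}

We come to the key step. It is the reason for taking $P$ of degree $r$.

\begin{prop} \label{P:finite}
With $\xi$ as in Lemma~\ref{L:on curve}, the elements $\partial^{[J]}(\lambda(\xi)_\alpha)$, for all periods $\lambda$ and all $\alpha, J$, span a $\calB$-vector space of dimension at most $r$.
\end{prop}
\begin{proof}
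Let $\tau$ be the substitution which fixes $\Omega$ and takes $t$ to $\epsilon t$. By Lemma~\ref{L:rings}(c), it is an automorphism of $\calC_0$.
Since $\epsilon^\sharp = 1$, it fixes $[t]$ and hence each $A^{(d)}$.
It also fixes the vector $x$ of Lemma~\ref{L:on curve}: we have $x = A^{(d)} \sigma^d(x)$, and $\tau$ fixes $\sigma^d(x)$ modulo any given $p^N$ once $d$ is large.

Choose $m$ so that $\prod_{j=1}^r (1-\epsilon^j)$ divides $\varpi^{p^m-1}$ in $\FF_p[[\varpi]]$. Put
\[
P_i'(T) = P_i(T) + (\varpi u_i)^{p^m} z_i \prod_{j=1}^r \frac{T/t - \epsilon^j}{1 - \epsilon^j}.
\]
This polynomial has degree $r$, and its coefficients differ from the $a_{ij}$ by small moderate elements.
Let $\theta$ be the substitution which takes $P$ to $P'$ and fixes the rest of $\mathcal T$. Then
\[
\theta(z_i) = P_i'(t) = (1+\varpi u_i)^{p^m} z_i, \qquad \theta\tau^j(z) = P'(\epsilon^j t) = P(\epsilon^j t) = \tau^j(z) \quad (1 \leq j \leq r).
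\]
By Definition~\ref{D:substitution}, $\theta\tau^j = \tau^j$ on $W(\ol K)$ for $1 \leq j \leq r$.

Let $\lambda$ be a period and put $v = \sigma^{-m}(\lambda(\xi))$.
By Lemma~\ref{L:on curve}, $v = bx$ for a row vector $b \in \calB^r$.
The vectors $b, \tau b, \dots, \tau^r b$ are linearly dependent over the field $\calC_0$.
After applying a power of $\tau^{-1}$ to a relation, we get $b = \sum_{j=1}^r c_j \tau^j(b)$ with $c_j \in \calC_0$.
Since $\tau$ fixes $x$, this gives $v = \sum_{j=1}^r c_j \tau^j(v)$. Now apply $\theta$:
\[
\theta(v) = \sum_{j=1}^r \theta(c_j)\, \tau^j(v) = \sum_{j=1}^r \theta(c_j)\, \tau^j(b)\, x \in \calC x_1 + \cdots + \calC x_r.
\]
By Lemma~\ref{L:extract} and Lemma~\ref{L:rings}(a), every $\partial^{[J]}(\lambda(\xi)_\alpha)$ lies in $\sum_i \calB\, \sigma^m(x_i)$.
\end{proof}

It remains to remove the dependence of $\calB$ on the curve.
As in the theorem of Grauert--M\"ulich, we do this by varying the curve through a fixed point.
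Put $\calB_0 = \calB \cap W(\ol K)[1/p]$ and $K_1 = \ol\FF_p(z)$.
Let $\calA$ be the completion of $\QQ_p(z)$ for the Gauss norm.
Let $\calA^\dagger \subset \calA$ be the union of the rings $\ZZ_p[z,h^{-1}]^\dagger[1/p]$ over all $h \in \ZZ_p[z]$ not divisible by $p$; it is a field.
Lifting an $\FF_p$-basis of $\ol\FF_p$ and multiplying by the $[z]^\alpha$ for $\alpha \in I$, we obtain an orthonormal basis of $W(K_1^{\perf})[1/p]$ over $\calA$.

\begin{lemma} \label{L:descent}
The field $\calB_0$ has the following properties.
\begin{enumerate}
\item[(a)] Elements of $W(\ol K)[1/p]$ which are linearly dependent over $\calB$ are so over $\calB_0$.
\item[(b)] It is a $G_K$-stable subfield of $W(K_1^{\perf})[1/p]$, and the coordinates of its elements in the above basis lie in $\calA^\dagger$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), let $v_0 = \sum_{i \geq 1} c_i v_i$, where $v_i \in W(\ol K)[1/p]$, $c_i \in \calB$, and $v_1, v_2, \dots$ are independent over $\calB$.
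If a substitution $\theta$ fixes $z$, then $\sum (\theta(c_i) - c_i) v_i = 0$. Hence $\theta(c_i) = c_i$ by Lemma~\ref{L:rings}(a,c).

Replace each $a_{i0}$ in $\mathcal T$ by $z_i$. For any element $s$ of this new transcendence basis other than the $z_i$, and any $j$, there is a substitution which adds $\varpi^{1/p^j}$ to $s$ and fixes the other elements.
Suppose that some $c_i$ has a digit outside $\ol K$, and let $y$ be the first one. All of these substitutions fix $y$ modulo $\varpi^{p-1}$.
Letting $j$ grow, we see that the Taylor series of $y$ in $s$ is constant.
So the minimal polynomial of $y$ over $\FF_p(\mathcal T)$ is invariant under translation in $s$, and does not involve $s$.
As this holds for each $s$, we get $y \in \ol K$, a contradiction.

For (b), let $y = y(t) \in \calK$ be separable of degree $e$ over $K_1$, and put $\kappa = \ol\FF_p(a_{ij})$.
Since $\kappa(t)$ is purely transcendental over $K_1$ and $y \in \Omega(t)$, we have $\kappa(t,y) = \kappa'(t)$ with $[\kappa':\kappa] = e$.
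For a second variable $t'$, the field $\kappa(t,t')$ is purely transcendental over $\ol\FF_p(P(t),P(t'))$, a rational function field in $2n$ variables.
So $y(t)$ and $y(t')$ generate an extension of $\kappa(t,t')$ of degree $e^2$. It is contained in $\kappa'(t,t')$, whence $e=1$.
Thus $\ol K \cap \calK^{\perf} = K_1^{\perf}$.

Distinct prime divisors of $\AAA^n_{\ol\FF_p}$ meet the curve $P$ in disjoint nonempty sets, and substituting $P(t)$ multiplies degrees by $r$.
So $\calB_0$ consists of the elements $p^{-j} \sum p^i [y_i]$ such that, for some nonzero $\ol h \in \FF_p[z]$, each $\ol h^{\,i+1} y_i$ lies in $\ol\FF_p[z]^{\perf}$ and has degree $O(i+1)$.
This condition is stable under $G_K$.
Lift $\ol h$ to $h \in \ZZ_p[z]$ of the same degree, and let $c = \sum p^i[y_i]$.
Expanding $h^{2N} = ([\ol h] + (h - [\ol h]))^{2N}$, we see that modulo $p^N$, the element $h^{2N} c$ is a sum of monomials in $[z]$, with nonnegative fractional exponents, of degree $O(N)$.
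So each coordinate of $c$ is congruent modulo $p^N$ to $h^{-2N}$ times a polynomial of degree $O(N)$. This means that it lies in $\ZZ_p[z,h^{-1}]^\dagger$.
\end{proof}

\begin{theorem} \label{T:hull}
On some dense open $V' \subseteq V$, there is an overconvergent $F$-isocrystal $\calN$ with a nonzero convergent unit-root subobject whose representation is a subquotient of $\rho$.
\end{theorem}
\begin{proof}
Let $\rho_0 \subseteq \rho$ be the subrepresentation generated by $\xi$, and put $\calU = \Hom_{G_K}(\rho_0, R^{\ur}[1/p])$.
This is the unit-root $F$-isocrystal on $V$ with representation $\rho_0^\vee$, and
\[
\calU \otimes_R W(\ol K) = \Hom(\rho_0, W(\ol K)[1/p]).
\]
For a period $\lambda$, the maps $\lambda_\alpha \colon \eta \mapsto \lambda(\eta)_\alpha$ belong to $\calU$.
Let $M \subset \calU \otimes_R \calA$ be the $\calA^\dagger$-span of all the $\partial^{[J]} \lambda_\alpha$. It is nonzero by Lemma~\ref{L:periods}.

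By Proposition~\ref{P:finite} and Lemma~\ref{L:descent}(a), the values of these maps at $\xi$ span a $\calB_0$-space of dimension at most $r$.
Since $\calB_0$ is $G_K$-stable, the same holds at each translate of $\xi$.
Hence any $1 + r \dim \rho_0$ of the maps satisfy a nontrivial relation over $\calB_0$.
This relation holds in $\calU \otimes_R W(K_1^{\perf})$. Taking coordinates as in Lemma~\ref{L:descent}(b) yields a nontrivial relation over $\calA^\dagger$.
So $M$ is finite-dimensional.

The space $M$ is stable under differentiation, and hence so is the $\calA^\dagger$-span $M'$ of $\sigma(M)$.
Every period has the form $\lambda = \sigma\lambda'$ for a period $\lambda'$, and then
\[
\lambda_\alpha = \sum_{a \in \{0,\dots,p-1\}^n} z^a\, \sigma\bigl(\lambda'_{(\alpha+a)/p}\bigr).
\]
Hence $M \subseteq M'$. As $\dim M' \leq \dim M$, we have $M = M'$.

Choose a basis of $M$ inside $\calU$. The matrices of the $\partial/\partial z_i$ and of $\sigma$, and the inverse of the latter, have entries in one ring $\ZZ_p[z,h^{-1}]^\dagger[1/p]$, where we may assume that $V' = \{h \neq 0\}$ lies in $V$.
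A finite free module over this ring with an integrable connection and a compatible Frobenius isomorphism is an overconvergent $F$-isocrystal \cite[\S 2.5]{berthelot}.
Let $\calN$ be its dual. The inclusion of $M$ gives a nonzero map $\calU^\vee \to \calN$ of convergent $F$-isocrystals on $V'$, whose image is the required subobject.
\end{proof}

\section{Companions} \label{sec:final}

\subsection{Proof of the main theorems}

We first find the companion among the constituents of $\calN$, and then reduce the general case to this one.

\begin{prop} \label{P:companion}
Under Hypothesis~\ref{H:main}, $\calE$ has a crystalline companion.
\end{prop}
\begin{proof}
Take $V'$ and $\calN$ as in Theorem~\ref{T:hull}.
Let $\calN_1,\dots,\calN_l$ be those irreducible constituents of $\calN \otimes \Qbar_p$ which have some Frobenius eigenvalue that is algebraic and a unit in $\Qbar_\ell$.
By Theorem~\ref{T:known}(a) and parts (ii), (iii) of Theorem~\ref{T:deligne}, all eigenvalues of $\calN_j$ are then of this kind.
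So $\calN_j$ has an irreducible $\ell$-adic companion $\calE_j$, and this is an \'etale sheaf \cite[1.3.14]{weil2}.

By Theorem~\ref{T:hilbert}, choose a curve $C \to V'$ through an ordinary point, such that $\pi_1(C)$ and $\pi_1(V')$ have the same image on $\calE \oplus \bigoplus_j \calE_j$.
Shrink $C$ so that $\calF_C$ and $\calN|_C$ have constant Newton polygons.
By Theorem~\ref{T:known}(c), the objects $\calF' = \calF_C \otimes_L \Qbar_p$ and $\calN_j|_C$ are irreducible.

By Theorem~\ref{T:hull} and Proposition~\ref{P:rho}(c), $\calN|_C$ has an irreducible convergent unit-root subobject $\calV$ whose representation is a constituent of $\rho_C$.
Then $\calV$ embeds in some irreducible overconvergent constituent of $\calN|_C$. It also occurs in the part of slope $0$ of some irreducible constituent of $\calF_C$.
By Theorem~\ref{T:minimal}, $\calV$ is the first step of the slope filtration of both constituents, and they are isomorphic.

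Now $\calF_C \otimes_{\QQ_p} \Qbar_p$ is a sum of Galois conjugates of $\calF'$, and $\calN$ is defined over $\QQ_p$.
So $\calF'$ itself is a constituent of $\calN|_C \otimes \Qbar_p$.
Its eigenvalues are algebraic $\ell$-adic units, so $\calF' \cong \calN_j|_C$ for some $j$.
Hence $\calE|_C \cong \calE_j|_C$, and by the choice of $C$ we get $\calE|_{V'} \cong \calE_j$.
Thus $\calN_j$ is a companion of $\calE|_{V'}$, and we conclude by Theorem~\ref{T:known}(d).
\end{proof}

\begin{theorem} \label{T:main}
For $\ell \neq p$, every algebraic $\ell$-adic coefficient $\calE$ on $X$ has a crystalline companion.
\end{theorem}
\begin{proof}
If a coefficient object has a crystalline companion $\calF$, then so does each of its constituents: by Theorem~\ref{T:known}(b,c), these are the \'etale companions of the constituents of $\calF$. The converse is clear.

We may assume that $X$ is connected of dimension $n \geq 1$.
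By Theorem~\ref{T:known}(d), we may shrink $X$ so that it has a finite \'etale map $\pi$ to a dense open $U \subseteq \GG_m^n$ over $\FF_p$.
Since $\calE$ is a summand of $\pi^*\pi_*\calE$, it suffices to treat the constituents of $\pi_* \calE$.
So we may assume that $X = U$ and that $\calE$ is irreducible. After a constant twist by an algebraic number, its determinant has finite order, and it is then an \'etale sheaf.

By Theorem~\ref{T:deligne}(iv) for $\calE^\vee$, the slopes of $\calE$ at closed points are bounded below, at every place above $p$.
At our chosen place they have bounded denominators, by Theorem~\ref{T:known}(b,e) applied to curves; so there is a least one, say $\mu$.
Choose a number field containing the coefficients of the characteristic polynomials, whose value group at the chosen place contains $\mu$.
By strong approximation, it has an element which has valuation $-\mu$ at the chosen place, has large valuation at the other places above $p$, is a unit above $\ell$, and is integral elsewhere.
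The constant twist of $\calE$ by this element satisfies Hypothesis~\ref{H:main}. Apply Proposition~\ref{P:companion} and undo the twists.
\end{proof}

\begin{cor} \label{C:main}
Theorems~\ref{T:deligne} and~\ref{T:companion} hold.
\end{cor}
\begin{proof}
Theorem~\ref{T:companion} is Theorem~\ref{T:known}(b) if $\ell' \neq p$, and Theorem~\ref{T:main} if $\ell \neq p = \ell'$.
If $\ell = \ell' = p$, pass through an \'etale companion.
Part (vi) of Theorem~\ref{T:deligne} follows from part (ii), Theorem~\ref{T:companion}, and Theorem~\ref{T:known}(c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{abe}
T. Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, \textit{J. Amer. Math. Soc.} \textbf{31} (2018), 921--1057.

\bibitem{abe-esnault}
T. Abe and H. Esnault, A Lefschetz theorem for overconvergent isocrystals with Frobenius structure, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{52} (2019), 1243--1264.

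\bibitem{berthelot}
P. Berthelot, Cohomologie rigide et cohomologie rigide \`a supports propres, premi\`ere partie, Pr\'epublication 96-03, Universit\'e de Rennes 1, 1996.

\bibitem{christol}
G. Christol, Ensembles presque p\'eriodiques $k$-reconnaissables, \textit{Theoret. Comput. Sci.} \textbf{9} (1979), 141--145.

\bibitem{colmez}
P. Colmez, $(\varphi,\Gamma)$-modules et repr\'esentations du mirabolique de $\GL_2(\QQ_p)$, \textit{Ast\'erisque} \textbf{330} (2010), 61--153.

\bibitem{daddezio}
M. D'Addezio, Parabolicity conjecture of $F$-isocrystals, \textit{Ann. of Math.} \textbf{198} (2023), 619--656.

\bibitem{dejong}
A.J. de Jong, Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic, \textit{Invent. Math.} \textbf{134} (1998), 301--333.

\bibitem{sga7}
P. Deligne, Th\'eor\`eme d'int\'egralit\'e, appendix to Expos\'e XXI of \textit{SGA 7 II}, Lecture Notes in Math. 340, Springer, 1973.

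\bibitem{weil2}
P. Deligne, La conjecture de Weil, II, \textit{Publ. Math. IH\'ES} \textbf{52} (1980), 137--252.

\bibitem{deligne-finite}
P. Deligne, Finitude de l'extension de $\QQ$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie, \textit{Moscow Math. J.} \textbf{12} (2012), 497--514.

\bibitem{drinfeld}
V. Drinfeld, On a conjecture of Deligne, \textit{Moscow Math. J.} \textbf{12} (2012), 515--542.

\bibitem{flanders}
H. Flanders, On spaces of linear transformations with bounded rank, \textit{J. London Math. Soc.} \textbf{37} (1962), 10--16.

\bibitem{kato}
K. Kato, Logarithmic structures of Fontaine--Illusie, in \textit{Algebraic Analysis, Geometry, and Number Theory}, Johns Hopkins Univ. Press, 1989, 191--224.

\bibitem{semistable}
K.S. Kedlaya, Semistable reduction for overconvergent $F$-isocrystals, I, \textit{Compos. Math.} \textbf{143} (2007), 1164--1212.

\bibitem{notes}
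K.S. Kedlaya, Notes on isocrystals, \textit{J. Number Theory} \textbf{237} (2022), 353--394.

\bibitem{K1}
K.S. Kedlaya, \'Etale and crystalline companions, I, \textit{\'Epijournal G\'eom. Alg\'ebrique} \textbf{6} (2022), article 20. We follow the numbering by subsections with which this paper is cited in \cite{K2}; the journal numbers statements by section.

\bibitem{K2}
K.S. Kedlaya, \'Etale and crystalline companions, II, arXiv:2008.13053, version of March 2026.

\bibitem{kedlaya-liu}
K.S. Kedlaya and R. Liu, Relative $p$-adic Hodge theory: foundations, \textit{Ast\'erisque} \textbf{371} (2015).

\bibitem{lafforgue}
L. Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, \textit{Invent. Math.} \textbf{147} (2002), 1--241.

\bibitem{vlafforgue}
V. Lafforgue, Estim\'ees pour les valuations $p$-adiques des valeurs propres des op\'erateurs de Hecke, \textit{Bull. Soc. Math. France} \textbf{139} (2011), 455--477.

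\bibitem{langton}
S. Langton, Valuative criteria for families of vector bundles on algebraic varieties, \textit{Ann. of Math.} \textbf{101} (1975), 88--110.

\bibitem{lestum-trihan}
B. Le Stum and F. Trihan, Log-cristaux et surconvergence, \textit{Ann. Inst. Fourier} \textbf{51} (2001), 1189--1207.

\bibitem{ssw}
L.W. Small, J.T. Stafford, and R.B. Warfield, Jr., Affine algebras of Gelfand--Kirillov dimension one are PI, \textit{Math. Proc. Cambridge Philos. Soc.} \textbf{97} (1985), 407--414.

\bibitem{taylor}
R. Taylor, Galois representations associated to Siegel modular forms of low weight, \textit{Duke Math. J.} \textbf{63} (1991), 281--332.

\bibitem{tsuzuki}
N. Tsuzuki, Minimal slope conjecture of $F$-isocrystals, \textit{Invent. Math.} \textbf{231} (2023), 39--109.

\end{thebibliography}
\end{document}
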